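\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,algorithm,algorithmic}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Critical Far Fields of Planar Flows]{Critical Far Fields of Steady\\
Navier--Stokes Flows in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The scale-invariant decay rate for steady Navier--Stokes flows is $|x|^{-1}$.
In three dimensions every small localized force drives a flow with this decay,
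and its far field is known. In the plane, existence and asymptotics have been
understood only for special forces. We settle both questions in the class of
small solutions. The method is a moment iteration from the theory of
crystalline defects, in which we let the truncated dipole moment vary with the
truncation radius. A small force with zero mean admits a small solution if and
only if its renormalized stresslet does not exceed a threshold, equal to
$\sqrt6$ times its torque to leading order. Every small solution in an exterior
domain is asymptotic to a source--vortex flow or, at the threshold, to a spiral
flow of Guillod and Wittwer.
\end{abstract}

\maketitle

\section{Introduction}

We study the far field of steady viscous flows in the plane that are at rest at
infinity,
\begin{equation}\label{eq:NS0}
 -\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \Div u=0,\qquad
 u(x)\to0\ \text{ as }|x|\to\infty,
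\end{equation}
where $f$ has compact support. The scaling of the equations singles out the
class $|u(x)|\le C/|x|$ and raises two questions. Which small forces admit a
small solution in this class? What is the leading term of such a solution at
infinity? In three dimensions every small force does, and Korolev and
\v Sver\'ak proved that the leading term is a Landau solution~\cite{KS}. The
planar questions belong to the long-standing problem of flows with zero limiting
velocity; see \cite[Ch.~XII]{Galdi} and \cite{Guillod,Sverak}.

Decay like $|x|^{-1}$ in the plane requires $\int f=0$. Even then the usual
perturbation argument fails: $u\otimes u$ is of size $|x|^{-2}$, so each Picard
iteration loses a logarithm.

For forces with zero mean, Guillod, Korobkov and Ren~\cite{GKR} constructed
solutions with finite Dirichlet integral, without a decay rate. Decay like
$|x|^{-1}$ has been obtained under symmetry assumptions~\cite{Yamazaki}, under
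compatibility conditions on the force~\cite{Guillod}, near fast rotating flows
outside a disc~\cite{HW}, and for small perturbations of a rotationally
symmetric force~\cite{MT}. In the opposite direction, Fujii~\cite{Fujii} proved
ill-posedness in critical Besov spaces. Guillod and Wittwer~\cite{GW} found exact
spiral solutions, and the simulations in~\cite{GW,Guillod} suggest that these
separate two far-field regimes. To our knowledge, no necessary and sufficient
condition for solvability and no classification of the far fields has been
proved.

Our approach comes from the work of Braun, Ortner, Wang and Zhang~\cite{BOWZ} on
crystalline defects, which builds on~\cite{BHO}. They write the far field as a
sum of multipoles and a remainder. The multipole coefficients are moments of the
nonlinear residual force. These are truncated at a finite radius and then
improved by alternately solving for the field and recomputing the moments. For
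point defects the truncated moments converge as the radius grows. For
\eqref{eq:NS0} the dipole moment need not converge, so we keep it as a function
of the radius. It then absorbs all the logarithms, and it obeys an ordinary
differential equation up to a rapidly decaying error.

The aim of this paper is to answer both questions with this equation. The
general criterion is Theorem~\ref{thm:main}. In its simplest form it reads as
follows. Fix $f$ with $\int f=0$ and put $m_{jk}=\int x_jf_k$. If
\begin{equation}\label{eq:crit}
 (m_{11}-m_{22})^2+(m_{12}+m_{21})^2<6\,(m_{12}-m_{21})^2,
\end{equation}
then for all small $\tau$ the force $\tau f$ admits exactly one solution with
$|x||u|\le\eps_0$, where $\eps_0$ is an absolute constant. If the reverse strict
inequality holds, there is no such solution for any small $\tau\ne0$.
Theorem~\ref{thm:ext} is the planar counterpart of the Korolev--\v Sver\'ak
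theorem. It implies, with no smallness assumption, that a flow decaying faster
than $|x|^{-1}$ decays like $|x|^{-2}$.

As in~\cite{KS}, the results concern small solutions. Above the threshold we do
not exclude solutions for which $\sup|x||u|$ is finite but large, and we do not
treat forces with nonzero mean. The reduction to an ordinary differential
equation uses the standard Lyapunov--Perron technique of centre manifold theory
\cite{Kirch,FS}. We prove the version that we need.

\subsection*{Outline}
Section~\ref{sec:back} recalls the Stokes multipoles and the exact solutions that
will appear as far fields. Section~\ref{sec:mom} introduces the moment iteration
and states the main theorems. Section~\ref{sec:ex} applies them to model
problems, and Section~\ref{sec:concl} lists what remains open. The proofs, and an
extension to the punctured plane, are in Section~\ref{sec:proofs}.

\subsection*{Notation}
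We identify $\R^2$ with $\C$, for points as well as vectors, and write
$z=x_1+ix_2=e^{t+i\theta}$, $r=|z|$ and $\partial=\frac12(\partial_1-i\partial_2)$.
The \emph{scaled velocity} is
\[
 U:=\bar z u=U_r+iU_\theta ,
\]
where $U_r/r$ and $U_\theta/r$ are the polar components of $u$. We regard it as a
function of $(t,\theta)$. The mean over $\theta$ is $\av{\cdot}$, and a dot
denotes $d/dt$.

A \emph{weight} is a positive function with $w(t)\le e^{|t-s|/2}w(s)$ for all
$s,t$. For continuous functions of $t$ or of $(t,\theta)$ we put
$\|U\|_w=\sup|U|/w$. The norms for the weights $1$, $e^{t/4}$, $e^{-t/2}$ and
$e^{|t|/2}$ are written $\|\cdot\|_\infty$, $\|\cdot\|_+$, $\|\cdot\|_-$ and
$\|\cdot\|_*$. Constants $C$ are absolute. Constants in asymptotic statements as
$r\to\infty$ may depend on the solution.

\section{Background: Steady planar flows and their multipole expansions}
\label{sec:back}

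\subsection{Steady planar flows}
To cover exterior flows with nonzero flux we allow a mass source. We consider
smooth solutions of
\begin{equation}\label{eq:NS}
 -\Delta u+\Div(u\otimes u)+\nabla p=f,\qquad \Div u=g\qquad\text{in }\R^2,
\end{equation}
where $f,g\in C_c^\infty(B_1)$ and $\int f=0$. The restriction to $B_1$ is
removed by scaling. We set $\delta:=\|f\|_\infty+\|g\|_\infty$.

Where $f$ and $g$ vanish, $U$ and the scaled vorticity
$\Omega=\partial_tU_\theta-\partial_\theta U_r$ satisfy
\begin{equation}\label{eq:vort}
 \partial_tU_r+\partial_\theta U_\theta=0,\qquad
 \big((\partial_t-2)^2+\partial_\theta^2\big)\Omega
 =U_r(\partial_t-2)\Omega+U_\theta\partial_\theta\Omega .
\end{equation}
Outside the support of the data, the flux and the torque
\begin{equation}\label{eq:inv}
 \Phi=2\pi\av{U_r},\qquad M=2\pi\av{(2-\partial_t)U_\theta+U_rU_\theta}
\end{equation}
do not depend on $t$. By the divergence theorem, $\Phi=\int g$ and
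$M=\Im\int\bar zf$. We encode them in
\[
 \phi=\frac{\Phi}{2\pi},\qquad \gamma=\frac{M}{2\pi(2+\phi)},\qquad
 \kappa=\phi+i\gamma,\qquad \kappa_0=\phi+\frac{iM}{4\pi}.
\]

\subsection{Multipole expansion of the Stokes field}
Up to an additive constant, the fundamental solution of the Stokes system is the
real-linear map $E(z)c=\frac1{8\pi}(-c\log|z|^2+\bar cz/\bar z)$. The
linearization of \eqref{eq:NS} is solved by
$u^{\rm St}=E*f+(2\pi\bar z)^{-1}*g$. Since $\int f=0$, Taylor's formula gives
\begin{equation}\label{eq:stokes}
 \bar zu^{\rm St}=\kappa_0+SA_0+O(\delta/r),\qquad
 Sa:=\Re(ae^{-2i\theta}),\qquad A_0:=\frac1{4\pi}\int zf .
\end{equation}
The field $Sa/\bar z$ is the \emph{stresslet} with moment $a\in\C$.

In complex notation $\Div(u\otimes u)=\partial(u^2)+\frac12\nabla|u|^2$. The
Stokes system with right-hand side $\partial q$ is solved by $K*q$, where
\begin{equation}\label{eq:Kdef}
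 K(z)c=-\frac1{8\pi}\Big(\frac cz+\frac{\bar cz}{\bar z^2}\Big)
 =-\frac{Sc}{4\pi\bar z}.
\end{equation}

\subsection{Exact far fields}
The constant $U=\kappa$ is the source--vortex flow with flux $\Phi$ and torque
$M$, a member of Hamel's family~\cite{Hamel}. The linearization of
\eqref{eq:vort} at this flow admits the vorticity $\Re e^{\lambda t-2i\theta}$ if
and only if
\begin{equation}\label{eq:disp}
 \lambda^2-(4+\phi)\lambda+2\kappa=0 .
\end{equation}
For small $\kappa$ we let $\lambda=\kappa/2+O(|\kappa|^2)$ be the small root, and
we define
\[
 \D:=2\gamma^2-\phi(4+\phi)^2 .
\]
The solutions in part (ii) below are due to Guillod and Wittwer~\cite{GW}. We
include a proof of the local statement that we use.

\begin{lemma}\label{lem:spiral}
There is $\eta>0$ such that the following holds for all sufficiently small
$\kappa$.

{\rm(i)} $\Re\lambda=-\frac1{32}\D\,(1+O(|\kappa|))$.

{\rm(ii)} A nonconstant solution of \eqref{eq:vort}, \eqref{eq:inv} that depends
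only on $\theta-\alpha t$, with $\|U\|_\infty+|\alpha|\le\eta$, exists if and
only if $\D>0$. This \emph{spiral} is unique up to rotation, and its amplitude
$\beta=2|\av{U_re^{2i\theta}}|$ satisfies $\beta^2=3\D\,(1+O(|\kappa|))$.
\end{lemma}

\section{Moment Iterations and the Solvability Threshold}\label{sec:mom}

\subsection{Truncated moments}
By \eqref{eq:Kdef}, the nonlinearity acts as a distribution of stresslets with
density $u^2=O(r^{-2})$. Its total moment may diverge. We therefore truncate it
at the radius where the field is evaluated. With $\vartheta(t)=\min\{1,e^t\}$,
define
\begin{equation}\label{eq:moment}
 a(t):=A_0\vartheta(t)+\frac1{4\pi}\int_{|y|<e^t}u(y)^2\,dy .
\end{equation}
The rest of the Stokes field is the \emph{predictor}
$P:=\bar zu^{\rm St}-\vartheta SA_0$. By \eqref{eq:stokes},
\begin{equation}\label{eq:P}
 \|P\|_\infty+\|P\|_++\|P-\kappa_0\|_-\le C\delta .
\end{equation}
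The rest of the nonlinear field, and the rate of change of the moment, are given
by
\[
 \K H(z):=-\bar z\int\big[K(z-y)-1_{|y|<|z|}K(z)\big]\frac{H(y)}{\bar y^2}\,dy,
 \qquad Q[U](t):=\tfrac12\av{U^2e^{2i\theta}} .
\]

\begin{lemma}\label{lem:K}
{\rm(i)} The real-linear operator $\K$ commutes with translations in $t$ and
$\theta$. There is $C_0$ such that $\|\K H\|_w\le C_0\|H\|_w$ for every weight
$w$.

{\rm(ii)} $\av{\K H}(t)=-\frac i2\int_t^\infty e^{2(t-s)}\Im\av{H}(s)\,ds$.

{\rm(iii)} If $\|H\|_*<\infty$ and $\dot a=\frac12\av{He^{2i\theta}}$, then
$v=(Sa+\K H)/\bar z$ solves the Stokes system with right-hand side
$-\partial(H/\bar z^2)$ in $\C\setminus\{0\}$.
\end{lemma}

\begin{lemma}\label{lem:equiv}
If $u$ solves \eqref{eq:NS} and $U$ is bounded, then
\begin{equation}\label{eq:system}
 U=P+Sa+\K[U^2],\qquad a(t)=A_0\vartheta(t)+\int_{-\infty}^tQ[U]\,ds .
\end{equation}
Conversely, a solution of \eqref{eq:system} with $\|U\|_\infty+\|U\|_+<\infty$
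defines a solution of \eqref{eq:NS}.
\end{lemma}

\subsection{The moment iteration}
We fix an absolute constant $\eps>0$ with $\eps\le1/64$, $32C_0\eps\le1$ and
$12\eps\le\eta$. Let $\Pi$ be the nearest-point projection of $\C$ onto the disc
$|a|\le\eps$. Once the moment is prescribed, the first equation of
\eqref{eq:system} can be solved with no logarithmic loss.

\begin{lemma}\label{lem:slave}
If $\|h\|_\infty\le2\eps$, the equation $U=h+\K[U^2]$ has exactly one solution
$\U[h]$ with $\|\U[h]\|_\infty\le4\eps$. For every weight $w$,
\begin{equation}\label{eq:lipU}
 \big\|\U[h]-\U[h']-(h-h')\big\|_w\le\tfrac13\|h-h'\|_w .
\end{equation}
For $\|P\|_\infty\le\eps$ and any continuous $a$, set
$\N_P[a]:=Q\big[\U[P+S\Pi a]\big]$. Then
\begin{equation}\label{eq:lipN}
 \|\N_P[a]-\N_{P'}[a']\|_w\le8\eps\big(\|a-a'\|_w+\|P-P'\|_w\big).
\end{equation}
\end{lemma}

\begin{algorithm}[H]
\caption{Iteration for the radius-dependent moment}\label{alg}
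\begin{algorithmic}[1]
\STATE Start from the Stokes moment $a_0=A_0\vartheta$.
\FOR{$n=0,1,2,\dots$}
\STATE \textit{Field}: $U_n=\U[P+S\Pi a_n]$.
\STATE \textit{Moment}: $a_{n+1}(t)=A_0\vartheta(t)+\int_{-\infty}^tQ[U_n]\,ds$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

Integration from $-\infty$ has norm $4$ for $\|\cdot\|_+$. By \eqref{eq:lipN},
the iteration is a contraction in this norm with constant $32\eps\le\frac12$. It
therefore converges for \emph{all} small data. We denote its unique fixed point
by $(\hat U,\hat a)$. By \eqref{eq:P},
\begin{equation}\label{eq:hat}
 \|\hat U\|_++\|\hat a\|_+\le C\delta .
\end{equation}
The fixed point solves \eqref{eq:system} if $|\hat a(t)|\le\eps$ for all $t$. The
question of solvability is thus reduced to the growth of $\hat a$.

\subsection{The far-field moment equation}
At large radii the predictor is close to the constant $\kappa_0$. We therefore
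study the autonomous problem. Throughout this subsection $\kappa$ is
sufficiently small.

\begin{lemma}\label{lem:G}
For each $c\in\C$ there is exactly one function $a^c$ with $\|a^c\|_*<\infty$,
$a^c(0)=c$ and $\dot a^c=\N_{\kappa_0}[a^c]$. It solves an ordinary differential
equation $\dot a=G(a)$. The function $G$ is continuous in $(c,\kappa)$,
$16\eps$-Lipschitz in $c$, and satisfies
\begin{equation}\label{eq:G}
 G(e^{i\psi}c)=e^{i\psi}G(c)\quad(\psi\in\R),\qquad G(c)=\lambda c+O(|c|^2).
\end{equation}
The field $U^c:=\U[\kappa_0+S\Pi a^c]$ equals $\kappa$ when $c=0$.
\end{lemma}

In particular, $s=|a^c|$ solves the scalar equation $\dot s=\Re G(s)$.

\begin{theorem}\label{thm:sign}
There is $s_*=s_*(\kappa)\in[0,\eps)$ such that
\[
 \Re G(s)<0\ \text{ for }0<s<s_*,\qquad \Re G(s)>0\ \text{ for }s_*<s\le\eps .
\]
If $\D\le0$, then $s_*=0$. If $\D>0$, then
$s_*^2=3\D\,(1+O(|\kappa|^{1/2}))$, and $U^c$ is a spiral whenever $|c|=s_*$.
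\end{theorem}

\begin{proof}[Outline of the proof]
A zero of $\Re G$ gives an orbit that rotates rigidly, and hence an exact spiral
flow. Lemma~\ref{lem:spiral} therefore locates all possible zeros. The signs
follow from \eqref{eq:G} and continuity in $\kappa$. The details are in
Section~\ref{sec:p3}.
\end{proof}

The next lemma attaches one orbit of the autonomous problem to the data. We call
its initial value $A$ the \emph{renormalized stresslet}.

\begin{lemma}\label{lem:track}
For small $\delta$ there is $A=A(f,g)\in\C$ such that
\begin{equation}\label{eq:track}
 \|\hat a-a^A\|_-+\|\hat U-U^A\|_-\le C\delta,\qquad |A-A_0|\le C\delta^2 .
\end{equation}
Let $\varphi_t$ be the flow of $G$. Then
$|A-\varphi_{-T}(\hat a(T))|\le C\delta e^{-T/4}$ for $T\ge0$, and $A$ depends
continuously on $(f,g)$ in the supremum norm.
\end{lemma}

\subsection{Solvability and classification of far fields}

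\begin{theorem}\label{thm:main}
There are absolute constants $\eps_0,\delta_0>0$ with the following property. Let
$\delta\le\delta_0$. Then \eqref{eq:NS} has a solution with
$\sup|x||u(x)|\le\eps_0$ if and only if
\[
 |A(f,g)|\le s_*(\kappa).
\]
In that case the velocity is unique in this class, and
$\sup|x||u(x)|\le C\delta$. As $r\to\infty$:
\begin{itemize}
\item[(a)] if $A=0$, then $U=\kappa+O(r^{-1/2})$;
\item[(b)] if $0<|A|<s_*$, then $\Re\lambda<0$ and $\sup_\theta|U-\kappa|$ lies
between two positive multiples of $r^{\Re\lambda}$;
\item[(c)] if $0<|A|=s_*$, then $U$ differs from a spiral by $O(r^{-1/2})$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:ext}
There is an absolute constant $\eps_1>0$ with the following property. Let $(u,p)$
solve the unforced Navier--Stokes equations outside a disc, and assume
$\limsup_{|x|\to\infty}|x||u(x)|<\eps_1$. Define $\kappa$ by \eqref{eq:inv}. Then
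$U$ has one of the three asymptotic behaviours in Theorem~\ref{thm:main}. If
$\D\le0$, only {\rm(a)} occurs.
\end{theorem}

No condition on the boundary of the disc is needed, so Theorem~\ref{thm:ext}
applies to flows outside an arbitrary bounded obstacle.

\section{Model Problems}\label{sec:ex}

The following applications are all analytic; we use no numerical computations.

\subsection{Weak forcing}

\begin{corollary}\label{cor:weak}
Let $f\in C_c^\infty(\R^2)$ with $\int f=0$, and consider \eqref{eq:NS0} with
force $\tau f$, where $\tau\ne0$ is sufficiently small. If \eqref{eq:crit} holds,
there is exactly one solution with $|x||u|\le\eps_0$. With
$\gamma=\tau(m_{12}-m_{21})/4\pi$, it satisfies
\[
 u(x)=\gamma\,\frac{x^\perp}{|x|^2}+O(|x|^{-1-\mu}),\qquad
 \mu=\Re\sqrt{4-2i\gamma}-2=\frac{\gamma^2}{16}+O(\gamma^4).
\]
If the reverse strict inequality holds, every solution has
$\sup|x||u|>\eps_0$.
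\end{corollary}

\begin{proof}
The numbers $m_{jk}$ are invariant under the Navier--Stokes scaling, so we may
assume that $f$ is supported in $B_1$. Here $\phi=0$, so
$s_*=\sqrt6|\gamma|+o(\tau)$. By \eqref{eq:track},
\[
 4\pi A=\tau\big(m_{11}-m_{22}+i(m_{12}+m_{21})\big)+O(\tau^2).
\]
Now apply Theorem~\ref{thm:main}.
\end{proof}

The last assertion applies in particular to the solutions constructed
in~\cite{GKR}. For an open set of profiles $f$, they do not become small in the
scale-invariant norm as $\tau\to0$.

\subsection{A pair of opposite forces}
Let $\varrho\in C_c^\infty(B_1)$ with $\int\varrho=1$, and take
\[
 f=\tau(\cos\chi\,\partial_1\varrho+\sin\chi\,\partial_2\varrho)\,e_1,
 \qquad 0\le\chi\le\pi/2 .
\]
This models two opposite forces whose arm makes the angle $\chi$ with their
direction. We have $4\pi|A_0|=|\tau|$ and $M=\tau\sin\chi$. The critical angle is
therefore
\[
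 \chi_*=\arcsin(1/\sqrt6)\approx24.1^\circ .
\]
For fixed $\chi>\chi_*$ and small $\tau$, the far field is a vortex, as in case
(b). For fixed $\chi<\chi_*$ and small $\tau\neq0$, there is no small solution.
The continuous function $\chi\mapsto\Re G(|A|)$ changes sign between any two such
angles, and $A\ne0$. Hence the spiral far field (c) occurs at an angle that tends
to $\chi_*$ as $\tau\to0$.

\subsection{Rapidly decaying flows}

\begin{corollary}\label{cor:gap}
A solution of the unforced equations outside a disc with $u=o(|x|^{-1})$
satisfies $u=O(|x|^{-2})$.
\end{corollary}

\section{Conclusion}\label{sec:concl}
We have determined which small localized data drive a small planar flow with
scale-invariant decay, and we have found all far fields of such flows. The
truncated moment of~\cite{BOWZ}, taken as a function of the radius, reduces both
problems to a scalar differential equation. Torque and inflow damp the stresslet,
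its self-interaction amplifies it, and the spiral is the unstable balance between
these effects.

Above the threshold we prove only that every solution leaves the small class. The
simulations in~\cite{Guillod} point to wakes with slower decay. Constructing
these, and treating a nonzero net force, will require arguments that are not
perturbative.

\section{Proofs and Extensions}\label{sec:proofs}

\subsection{Proof of the result in Section~\ref{sec:back}}

\begin{proof}[Proof of Lemma~\ref{lem:spiral}]
We use the following observation twice. Since $\partial_\phi\D(0)=-16\ne0$, an
analytic function $X(\phi,\gamma)$ that vanishes on the curve $\D=0$ satisfies
\begin{equation}\label{eq:divide}
 X=\big(-\tfrac1{16}\partial_\phi X(0)+O(|\kappa|)\big)\D .
\end{equation}

(i) If $\D=0$, then $\lambda=2i\gamma/(4+\phi)$ solves \eqref{eq:disp}. Moreover,
$\partial_\phi\Re\lambda(0)=\frac12$. Apply \eqref{eq:divide}.

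(ii) Let $\xi=\theta-\alpha t$ and $U_r=F(\xi)$. The first equation of
\eqref{eq:vort} gives $U_\theta=\alpha F+c_1$ for a constant $c_1$. Hence $F$ is
nonconstant and $\Omega=-(1+\alpha^2)F'$. After one integration the second
equation becomes
\[
 (1+\alpha^2)F''+(4\alpha-c_1)F'+4F+F^2={\rm const}.
\]
Multiplying by $F'$ and averaging gives $c_1=4\alpha$. Write $F=\phi+v$ with
$\av v=0$. Then \eqref{eq:vort} and \eqref{eq:inv} are equivalent to
\begin{gather}
 (1+\alpha^2)v''+(4+2\phi)v+v^2-\av{v^2}=0,\label{eq:ode}\\
 \alpha\big((2+\phi)(4+\phi)+\av{v^2}\big)=(2+\phi)\gamma .\label{eq:tq}
\end{gather}
A solution of \eqref{eq:ode} is even about a maximum point, so after a rotation
we may assume that $v$ is even. If $v$ is uniformly small, it is small in $C^2$
by \eqref{eq:ode}.

On even $2\pi$-periodic functions with zero mean, the kernel of
$\partial_\xi^2+4$ is spanned by $\cos2\xi$. Write $v=b\cos2\xi+v_\perp$, so that
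$\beta=|b|$. By the implicit function theorem, the component of \eqref{eq:ode}
orthogonal to $\cos2\xi$ has a unique small solution $v_\perp$. It is analytic in
$(b,\phi,\alpha)$, and
\[
 v_\perp=\tfrac1{24}b^2\cos4\xi+O\big(b^2(|b|+|\phi|+|\alpha|)\big).
\]
By uniqueness, $v$ is invariant under $\xi\mapsto\pi-\xi$, and is therefore
$\pi$-periodic. The shift by $\pi/2$ then corresponds to $b\mapsto-b$. With
$\sigma=b^2$, it follows that
\[
 2\av{v^2\cos2\xi}=b\,\sigma h_1(\sigma,\phi,\alpha),\qquad
 \av{v^2}=\sigma h_2(\sigma,\phi,\alpha),
\]
where $h_1,h_2$ are analytic and $h_1(0)=\frac1{24}$. Nonconstant solutions have
$b\ne0$. For them, the remaining component of \eqref{eq:ode} and equation
\eqref{eq:tq} read
\[
 2\phi-4\alpha^2+\sigma h_1=0,\qquad
 \alpha\big((2+\phi)(4+\phi)+\sigma h_2\big)=(2+\phi)\gamma .
\]
The Jacobian in $(\sigma,\alpha)$ at the origin is ${\rm diag}(\frac1{24},8)$.
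Hence there is a unique small solution $(\sigma,\alpha)$, analytic in
$(\phi,\gamma)$, and $\partial_\phi\sigma(0)=-48$. If $\D=0$, this solution is
$(0,\gamma/(4+\phi))$. By \eqref{eq:divide},
$\sigma=3\D\,(1+O(|\kappa|))$. A real $b\ne0$ exists exactly when $\D>0$, and its
two signs differ by a rotation.
\end{proof}

\subsection{Proofs of the results in Section~\ref{sec:mom}}\label{sec:p3}

\begin{proof}[Proof of Lemma~\ref{lem:K}]
(i) Substituting $y\mapsto zy$ gives
\[
 \K H(z)=-\int\big[K(1-y)-1_{|y|<1}K(1)\big]\frac{H(zy)}{\bar y^2}\,dy .
\]
This shows the invariance. The kernel is bounded by $C|y|^{-1}$ for
$|y|<\frac12$, by $C|1-y|^{-1}$ for $\frac12\le|y|\le2$, and by $C|y|^{-3}$ for
$|y|>2$. It remains integrable after multiplication by
$\max\{|y|^{1/2},|y|^{-1/2}\}$. This gives the bound, and also the continuity of
$\K H$.

(ii) Expand $(z-y)^{-1}$ and $(\bar z-\bar y)^{-2}$ in power series. The mean of
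$\bar zK(z-y)c$ over $\arg z$ vanishes when $|y|<r$. When $|y|>r$ it equals
\[
 -\frac{r^2}{8\pi}\Big(-\frac c{y^2}+\frac{\bar c}{\bar y^2}\Big)
 =\frac{ir^2}{4\pi}\Im\frac c{y^2}.
\]
Insert $c=H(y)/\bar y^2$ and integrate in $y$.

(iii) The assumption says that $4\pi(a(t)-a(0))$ is the signed integral of
$H/\bar y^2$ over the annulus between the radii $1$ and $e^t$. Using
\eqref{eq:Kdef}, we obtain
\[
 v(z)=-4\pi K(z)a(0)-\int\big[K(z-y)-1_{|y|<1}K(z)\big]\frac{H(y)}{\bar y^2}\,dy .
\]
Each field $K(\cdot)c$ solves the homogeneous Stokes system away from the origin.
The claim follows by Fubini's theorem, on testing with gradients and with
divergence-free fields supported in $\C\setminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:equiv}]
We have $u^2=U^2/\bar z^2$. By \eqref{eq:Kdef} and the definitions of $\K$ and
$Q$, the system \eqref{eq:system} is equivalent to \eqref{eq:moment} together
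with
\begin{equation}\label{eq:duhamel}
 u=u^{\rm St}-K*u^2 .
\end{equation}
Let $u$ solve \eqref{eq:NS} with $U$ bounded. Then $K*u^2=O(r^{-1}\log r)$. The
difference of the two sides of \eqref{eq:duhamel} solves the homogeneous Stokes
system in $\R^2$. It is biharmonic and tends to zero, so it vanishes.

Conversely, $\|U\|_+<\infty$ gives $|u|\le Cr^{-3/4}$. Inserting this bound
repeatedly in \eqref{eq:duhamel} improves it near the origin to $r^{-1/2}$, then
to $|\log r|$, and then to a constant. Thus $u$ is a bounded distributional
solution of \eqref{eq:NS}, and it is smooth by elliptic regularity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slave}]
If $\|U\|_\infty,\|U'\|_\infty\le4\eps$, then for every weight
\[
 \|\K[U^2-U'^2]\|_w\le8C_0\eps\|U-U'\|_w\le\tfrac14\|U-U'\|_w .
\]
Hence $U\mapsto h+\K[U^2]$ is a contraction of the ball $\|U\|_\infty\le4\eps$.
Comparing the iterates for $h$ and $h'$, both started at zero, gives
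$\|\U[h]-\U[h']\|_w\le\frac43\|h-h'\|_w$. One more use of the displayed estimate
gives \eqref{eq:lipU}. Finally, \eqref{eq:lipN} holds because $\Pi$ is
$1$-Lipschitz and $|Q[U]-Q[U']|\le4\eps\sup_\theta|U-U'|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
\emph{Step 1: The reduced equation.} By \eqref{eq:lipN}, the map
\begin{equation}\label{eq:LP}
 a\mapsto c+\int_0^t\N_{\kappa_0}[a]\,ds
\end{equation}
is a contraction for $\|\cdot\|_*$ with constant $16\eps\le\frac14$. Its fixed
point $a^c$ is Lipschitz in $(c,\kappa_0)$, and
$\|a^c-a^{c'}\|_*\le2|c-c'|$. Define $G(c):=\N_{\kappa_0}[a^c](0)$. The stated
continuity and Lipschitz bound follow from \eqref{eq:lipN}.

The problem is invariant under translations in $t$. Uniqueness therefore gives
$a^c(t+\cdot)=a^{a^c(t)}$, and so $\dot a^c=G(a^c)$. A rotation by the angle
$\psi/2$ multiplies both $a$ and $Q$ by $e^{i\psi}$. This proves the first
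identity in \eqref{eq:G}. In particular $G(0)=0$ and $a^0=0$. By
Lemma~\ref{lem:K}(i) and (ii), $\K[\kappa^2]$ is the constant $-i\phi\gamma/2$.
Hence $\kappa=\kappa_0+\K[\kappa^2]$, that is, $U^0=\kappa$.

\emph{Step 2: The linearized problem.} For $\|a\|_*<\infty$, let $W[a]$ be the
solution of $W=Sa+2\K[\kappa W]$ given by the Neumann series. Put
$\mathcal La:=\av{\kappa W[a]e^{2i\theta}}$. The operator $\mathcal L$ is
real-linear and commutes with multiplication by $e^{i\psi}$, so it is
complex-linear. It also commutes with translations. Therefore
\[
 \mathcal L e^{\nu t}=\ell(\nu)e^{\nu t}\qquad\text{for }|\nu|\le\tfrac14,
\]
where $\ell$ is continuous and $|\ell|\le C|\kappa|$. Brouwer's theorem gives a
point $\nu=\ell(\nu)=O(|\kappa|)$.

Let $W=W[e^{\nu t}]$. By Lemma~\ref{lem:K}(iii) with $H=2\kappa W$, the field
$W/\bar z$ solves the Navier--Stokes equations linearized at $\kappa/\bar z$. By
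the two symmetries,
\[
 W_r=\Re(p_1e^{\nu t-2i\theta}),\qquad W_\theta=\Re(p_2e^{\nu t-2i\theta})
\]
for constants $p_1,p_2$. The Neumann series gives $p_1=1+O(|\kappa|)$ and
$p_2=O(|\kappa|)$. The scaled vorticity is
$\Re\big((\nu p_2+2ip_1)e^{\nu t-2i\theta}\big)$, which is not zero. Hence $\nu$
solves \eqref{eq:disp}, and $\nu=\lambda$.

\emph{Step 3: The remainder.} Let $a=ce^{\lambda t}$ and
$V=\U[\kappa_0+S\Pi a]-\kappa$. By \eqref{eq:lipU}, $|V|\le2|c|e^{|t|/4}$.
Moreover,
\[
 V=S\Pi a+2\K[\kappa V]+\K[V^2],\qquad |\Pi a-a|\le|a|^2/\eps .
\]
Thus $\|V-W[a]\|_*\le C|c|^2$. Since
$Q[\kappa+V]=\av{\kappa Ve^{2i\theta}}+Q[V]$, we obtain
$\|\N_{\kappa_0}[a]-\lambda a\|_*\le C|c|^2$. So $a$ is a fixed point of
\eqref{eq:LP} up to an error $O(|c|^2)$, and $\|a^c-a\|_*\le C|c|^2$. By
\eqref{eq:lipN}, $G(c)=\lambda c+O(|c|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
\emph{Step 1: Zeros.} Suppose that $\Re G(s)=0$ for some $s\in(0,\eps]$. Write
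$G(s)=2i\alpha s$, where $|\alpha|\le8\eps$. Then $a^s=se^{2i\alpha t}$, so
$\Pi a^s=a^s$ and $Sa^s=s\cos2(\theta-\alpha t)$. By uniqueness in
Lemma~\ref{lem:slave}, $U^s$ depends only on $\theta-\alpha t$. By
Lemma~\ref{lem:K}(iii) it solves the Navier--Stokes equations away from the
origin. By Lemma~\ref{lem:K}(ii) its flux and torque are $\Phi$ and $M$. The
identity
\begin{equation}\label{eq:recover}
 Sa^s=U^s-\kappa_0-\K[(U^s)^2]
\end{equation}
shows that $U^s$ is not constant. Since $\|U^s\|_\infty+|\alpha|\le12\eps\le\eta$,
Lemma~\ref{lem:spiral} shows that $\D>0$ and that $U^s$ is a spiral. The spiral
is unique up to rotation, and \eqref{eq:recover} recovers $s$ from it. Hence
there is at most one zero.

By \eqref{eq:lipU}, $\|U^s-\kappa-Sa^s\|_\infty\le s/3$. Thus $\beta\ge s/3$, and
Lemma~\ref{lem:spiral} gives $s\le C|\kappa|^{1/2}$. Next,
\[
 \|U^s-\kappa-Sa^s\|_\infty=\|\K[(U^s)^2-\kappa^2]\|_\infty\le C(s+|\kappa|)s .
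\]
Hence $\beta=s(1+O(|\kappa|^{1/2}))$, and so
$s^2=3\D\,(1+O(|\kappa|^{1/2}))$.

\emph{Step 2: Signs.} By Step 1, $\Re G(\eps)\ne0$ for all $\kappa$ in a small
disc about the origin. By continuity its sign is constant on this disc. Take
$\kappa$ real and positive. Then $\D<0$ and $\Re\lambda>0$. By \eqref{eq:G},
$\Re G(s)>0$ for small $s$, and there is no zero in $(0,\eps]$. Therefore
$\Re G(\eps)>0$ for every small $\kappa$.

If $\D\le0$, there is no zero, so $\Re G>0$ on $(0,\eps]$. If $\D>0$, then
$\Re\lambda<0$, so $\Re G(s)<0$ for small $s$. Hence a zero $s_*$ exists. It is
unique, and the signs are as stated.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:track}]
We look for an autonomous solution of the form $\hat a+d$, where
\[
 d(t)=-\int_t^\infty
 \big(\N_{\kappa_0}[\hat a+d]-\N_P[\hat a]-A_0\dot\vartheta\big)\,ds .
\]
By \eqref{eq:lipN}, the right-hand side is a contraction in $d$ for
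$\|\cdot\|_-$, with constant $16\eps$. At $d=0$ its norm is at most $C\delta$, by
\eqref{eq:P} and because $\dot\vartheta=e^t1_{t<0}$. Hence there is a fixed point
with $\|d\|_-\le C\delta$. The function $\hat a+d$ solves
$\dot a=\N_{\kappa_0}[a]$ and has finite norm $\|\cdot\|_*$. It therefore equals
$a^A$ with $A:=\hat a(0)+d(0)$. The bound on $\hat U-U^A$ follows from
\eqref{eq:lipU} and \eqref{eq:P}.

By \eqref{eq:hat}, $|Q[\hat U]|\le C\delta^2e^{t/2}$. For $t\ge0$ we also have
\[
 |Q[U^A]-Q[\hat U]|\le C\delta e^{t/4}\cdot\delta e^{-t/2}.
\]
Consequently
\[
 A-A_0=\int_{-\infty}^0Q[\hat U]\,ds-\int_0^\infty\big(Q[U^A]-Q[\hat U]\big)\,ds
 =O(\delta^2).
\]
The map $\varphi_{-T}$ has Lipschitz constant at most
$e^{16\eps T}\le e^{T/4}$, and $|\hat a(T)-a^A(T)|\le C\delta e^{-T/2}$. This
gives the estimate for $A-\varphi_{-T}(\hat a(T))$. For fixed $T$, the quantity
$\varphi_{-T}(\hat a(T))$ is continuous in the data, by \eqref{eq:lipN} and
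Lemma~\ref{lem:G}. So $A$ is a uniform limit of continuous functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\eps_0=\eps/8$. Choose $\delta_0$ so small that the preceding results apply
and that all bounds of the form $C\delta$ below are at most $\eps_0$.

\emph{Necessity and uniqueness.} Let $u$ be a solution with
$\|U\|_\infty\le\eps_0$. By Lemma~\ref{lem:equiv}, $(U,a)$ solves
\eqref{eq:system}. The first equation gives
\[
 \|a\|_\infty\le\eps_0+C\delta+C_0\eps_0^2<\eps/2 .
\]
Thus $\Pi a=a$ and $U=\U[P+Sa]$. Since $u$ is bounded, $\|a\|_+<\infty$. So
$(U,a)$ is the fixed point $(\hat U,\hat a)$ of Algorithm~\ref{alg}, which proves
uniqueness.

Suppose that $|A|>s_*$. Since $|A|<\eps$, Theorem~\ref{thm:sign} shows that
$|a^A(t)|\ge\eps$ for all large $t$. Together with \eqref{eq:track}, this
contradicts $\|\hat a\|_\infty<\eps/2$.

\emph{Sufficiency.} Let $|A|\le s_*$. By Theorem~\ref{thm:sign}, $|a^A|$ is
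nonincreasing, so $|a^A(t)|\le|A|\le C\delta$ for $t\ge0$. Using
\eqref{eq:track} for $t\ge0$ and \eqref{eq:hat} for $t\le0$, we obtain
$\|\hat a\|_\infty\le C\delta$. Hence $\Pi\hat a=\hat a$, and
$\|\hat U\|_\infty\le C\delta$ by \eqref{eq:lipU}. By Lemma~\ref{lem:equiv},
$\hat U/\bar z$ is a solution.

\emph{Asymptotics.} By \eqref{eq:track}, $U=U^A+O(r^{-1/2})$. This proves (a),
since $U^0=\kappa$. It proves (c) by Theorem~\ref{thm:sign}.

In case (b), $\D>0$ and hence $\Re\lambda<0$. The function $s(t)=|a^A(t)|$ stays
in $(0,s_*)$ and tends to zero. By \eqref{eq:G},
\[
 \dot s/s=\Re\lambda+O(s).
\]
So $s$ decays exponentially and is integrable at $+\infty$. It follows that
$s(t)e^{-t\Re\lambda}$ has a positive limit. Since $|\dot s|\le16\eps s$, the
function $s$ is a weight. Applying \eqref{eq:lipU} with this weight gives
\[
 \tfrac23s(t)\le\sup_\theta|U^A-\kappa|\le\tfrac43s(t).
\]
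As $\Re\lambda>-\frac12$, the error $O(r^{-1/2})$ is negligible, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
After scaling, the equations and the bound $|x||u|\le\eps_1$ hold for
$|x|>\frac18$. We use the standard interior estimate: a solution of the unforced
equations in $B_2$ with $|u|\le m\le1$ satisfies $|\nabla u|+|\nabla^2u|\le Cm$
in $B_1$, with no assumption on the pressure (cf.~\cite{ST}). By scaling,
\[
 |\nabla^ku|\le C\eps_1|x|^{-1-k}\qquad\text{for }k\le2,\ |x|\ge\tfrac14 .
\]
The equation then gives $|\nabla p|\le C\eps_1|x|^{-3}$. After subtracting a
constant, $|p|\le C\eps_1|x|^{-2}$.

Let $0\le\zeta\le1$ be smooth, with $\zeta=0$ in $B_{1/4}$ and $\zeta=1$ outside
$B_{1/2}$. Then $(\zeta u,\zeta p)$ solves the equations \eqref{eq:NS} with data
$f,g\in C_c^\infty(B_1)$ of size $\delta\le C\eps_1$. The integral $\int f$ equals
the momentum flux through any circle of radius $R>1$. This flux is $O(1/R)$, so
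$\int f=0$. For small $\eps_1$, Theorem~\ref{thm:main} applies to $\zeta u$. It
gives $|A|\le s_*$ and one of (a)--(c). If $\D\le0$, then $s_*=0$, which forces
(a).
\end{proof}

\subsection{Proof of Corollary~\ref{cor:gap}}
Theorem~\ref{thm:ext} applies, and $U\to0$. So the far field is not a spiral, and
$\kappa=0$. Thus $\D=0$, and case (a) gives $u=O(r^{-3/2})$. We scale and cut off
$u$ as in the previous proof. Since $u^2=O(r^{-3})$,
\[
 K*u^2=K(z)\int u^2+O(r^{-2}\log r).
\]
Insert this and \eqref{eq:stokes} in \eqref{eq:duhamel}. The terms homogeneous of
degree $-1$ must cancel, because $u=o(r^{-1})$. Hence $u=O(r^{-2}\log r)$. Now
$u^2=O(r^{-7/2})$, so the error in the last display improves to $O(r^{-2})$, and
$u=O(r^{-2})$.\qed

\subsection{Flows in the punctured plane}
In three dimensions, a solution in $\R^3\setminus\{0\}$ for which $|x||u|$ is
small is a Landau solution, and is therefore self-similar~\cite{MiT}. The moment
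equation gives the planar classification, which contains further solutions.

\begin{theorem}\label{thm:punct}
For small $\kappa$ and $|c|\le s_*$, the field $U^c/\bar z$ solves the unforced
equations in $\R^2\setminus\{0\}$. Every solution there for which $\sup|x||u|$ is
sufficiently small has this form. It is therefore a source--vortex flow, a
spiral, or a connecting solution with $0<|c|<s_*$. For each $\kappa$ with $\D>0$,
the connecting solution is unique up to rotation and scaling. Its scaled velocity
approaches the set of spirals as $r\to0$ and tends to $\kappa$ as $r\to\infty$.
\end{theorem}

\begin{proof}
If $|c|\le s_*$, then $|a^c|\le s_*$ on $\R$. So $\Pi a^c=a^c$, and
Lemma~\ref{lem:K}(iii) gives the first claim.

Conversely, let $u$ be a small solution and let $a$ be any primitive of $Q[U]$.
Put $V=U-Sa-\K[U^2]$. By Lemma~\ref{lem:K}, $V/\bar z$ solves the homogeneous
Stokes system away from the origin, and $|V|\le C(1+|t|)$. Its Fourier mode
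$n\ne0$ has a biharmonic stream function. This is a combination of $r^{\pm n}$
and $r^{2\pm n}$, together with $r\log r$ when $|n|=1$. The growth bound leaves
only the power $r^0$, with $|n|=2$. In the mode $n=0$, $V_r$ is constant and
$V_\theta$ is a combination of $1$, $r^2$ and $r^2\log r$, so it is constant too.

Thus $V=\kappa_0+Sc'$ for some constants $\kappa_0$ and $c'$, and we absorb $c'$
into $a$. By Lemma~\ref{lem:K}(ii), $\kappa_0$ corresponds to the flux and torque
of $u$. The identity $\kappa_0+Sa=U-\K[U^2]$ shows that $\kappa_0$ and $a$ are
uniformly small. Hence $a=a^c$ and $U=U^c$ with $c=a(0)$. Since $|a|$ stays below
$\eps$, Theorem~\ref{thm:sign} gives $|c|\le s_*$.

If $0<|c|<s_*$, then $|a^c|$ decreases from $s_*$ at $t=-\infty$ to $0$ at
$t=+\infty$. Any two such orbits differ by a translation in $t$ and a rotation.
The limits of $U^c$ follow because $U^c(t,\cdot)=U^{a^c(t)}(0,\cdot)$, and
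$U^c(0,\cdot)$ is Lipschitz in $c$ by \eqref{eq:lipU}.
\end{proof}

\end{document}
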